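\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Note}
\numberwithin{equation}{section}

\title{Orbit averaging for the gravitational Vlasov--Poisson--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

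\begin{abstract}
We study a spherical star cluster in a harmonic confining field, described by the three-dimensional gravitational Vlasov--Poisson--Landau system with Coulomb collisions. Orbital motion is much faster than collisional relaxation. Since the work of H\'enon (1961) and Cohn (1979), the slow evolution has been computed from an orbit-averaged Fokker--Planck equation with a self-consistent potential. We derive this equation rigorously. The data are smooth equilibria with Gaussian tails which decrease with the energy; neither their mass nor their distance from a Maxwellian is assumed small. We prove that the averaged equation has a unique local smooth solution, and that weak solutions of the kinetic system follow it for a time of the order of the relaxation time. The error is of the order of the ratio between the two time scales, and this order is sharp.

\vspace{5pt}\noindent
{\sc Keywords:} Averaging; Vlasov--Poisson--Landau system; orbit-averaged Fokker--Planck equation; energy--Casimir method.

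\vspace{5pt}\noindent
{\sc AMS Classification (MSC 2020):} 35Q83; 35Q84; 35Q85; 35B25; 82C40.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the slow collisional evolution of a spherical star cluster. Write $z=(x,v)\in\R^3\times\R^3$ and $r=|x|$. With time measured in units of the relaxation time, the distribution function solves
\begin{equation}\label{eq:VPL}
\partial_t f^\eps+\frac1\eps X_{f^\eps}f^\eps=Q(f^\eps,f^\eps),
\qquad X_f=v\cdot\nabla_x-\nabla U_f\cdot\nabla_v ,
\end{equation}
where
\[
U_f=\frac{r^2}{2}+\phi_f,\qquad \phi_f=-\frac1{4\pi|x|}*\rho_f,\qquad \rho_f=\int f\dd v .
\]
The term $r^2/2$ is the potential of a uniform background. The small parameter $\eps$ is the ratio of the orbital time to the relaxation time. Finally, $Q$ is the Landau operator for Coulomb (or Newtonian) encounters,
\[
Q(k,f)=\nabla_v\cdot\big(a[k]\nabla_vf-b[k]f\big)=a[k]:\nabla_v^2f+8\pi kf,
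\]
\[
a[k]=\mathsf a*_vk,\qquad b[k]=\nabla_v\cdot a[k],\qquad
\mathsf a(u)=\frac{|u|^2I-u\otimes u}{|u|^3}.
\]
We call a function \emph{spherical} if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in O(3)$. In a spherical potential an orbit is labelled by its energy $H_f=|v|^2/2+U_f$ and its angular momentum $L=|x\times v|$. Let $\Pi_f$ be the average along the orbits of $X_f$. In Theorem~\ref{thm:main} we show that, as $\eps\to0$, spherical solutions of \eqref{eq:VPL} converge to the solution of
\begin{equation}\label{eq:OA}
\bar f=F(t,H_{\bar f},L),\qquad
\partial_tF+\big(\Pi_{\bar f}\,\partial_t\phi_{\bar f}\big)\,\partial_EF=\Pi_{\bar f}\,Q(\bar f,\bar f).
\end{equation}

This is the \emph{orbit-averaged Fokker--Planck equation}. H\'enon \cite{Hen} introduced it for distributions which depend on the energy only, and Cohn \cite{Coh79} integrated the version in $(E,L)$ numerically. It is the basis of the classical theory of globular clusters and of core collapse \cite{Coh80}, \cite[Section 7.4]{BT}, and its predictions are still being tested \cite{TH}. The passage from \eqref{eq:VPL} to \eqref{eq:OA} is known as the adiabatic approximation; see \cite{Cha} for a review. As far as we know, all existing derivations are formal, and there is no existence theory for \eqref{eq:OA}.

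To place the problem, recall the classical theory of weakly perturbed Hamiltonian systems \cite{Kha,FW}. There the Hamiltonian is given, one freezes its first integrals, and one averages the perturbation over their level sets. In \eqref{eq:VPL} the Hamiltonian is created by the solution, so the orbit of one star depends on the distribution of all the others. Moreover the fast dynamics is the Vlasov--Poisson flow, which dissipates nothing, and an error in the field enters \eqref{eq:VPL} multiplied by $1/\eps$.

The closest rigorous results on \eqref{eq:VPL} concern plasmas on the torus, near a homogeneous Maxwellian. Global solutions were constructed by Guo \cite{Guo}, and the weakly collisional regime was analysed by Chaturvedi, Luk and Nguyen \cite{CLN} and by Bedrossian, Zhao and Zi \cite{BZZ}. In that setting the limiting potential vanishes and there are no bound orbits. For large data one has renormalized solutions with a defect measure \cite{Vil}; see \cite{Wan} for recent work on weak--strong uniqueness for the Landau equation. In the absence of collisions, the stability of equilibria with $\partial_EF<0$ under spherical perturbations is well understood. The linear theory is due to Antonov \cite{Ant} and to Doremus, Feix and Baumann \cite{DFB}, and the nonlinear theory to Guo and Rein \cite{GR}, Guo and Lin \cite{GL}, and Lemou, M\'ehats and Rapha\"el \cite{LMR1}. These works deal with one fixed equilibrium. Here the equilibrium moves by an amount of order one, and the Casimir functionals are no longer conserved.

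Our convergence proof combines Arnold's energy--Casimir functional \cite{Arn} with the relative entropy method \cite{Daf}. As in \cite{GL}, further Casimirs control the negative directions of the functional, and Antonov's bound is obtained from a Hardy inequality, in the spirit of \cite{LMR2}. To solve \eqref{eq:OA} we avoid action--angle variables, which are singular on radial and circular orbits. We use instead the filtered time evolution introduced for gapped quantum systems in \cite{HW,BMNS}; the role of the gap is played by a lower bound on the radial frequencies.

Let us be clear about the scope of the result. The cluster is confined and the solutions are spherical, so we treat neither evaporation nor non-radial instabilities. The convergence is unconditional on a time interval which does not depend on $\eps$. On longer intervals it holds as long as the solution of \eqref{eq:OA} is regular and $f^\eps$ is bounded uniformly in $\eps$; we do not prove such a bound beyond the time given in Proposition~\ref{prop:weak}.

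Section~\ref{s:heur} contains two heuristic arguments. Assumptions and results are stated in Section~\ref{s:main}. The two existence results are proved in Section~\ref{s:exist} and the main theorem in Section~\ref{s:proof}. Appendix~\ref{app} contains an extension lemma and the proof that the rate is sharp.

\section{Heuristics}\label{s:heur}

Nothing in this section is used in the proofs. We write $F_E=\partial_EF$, and a bar marks objects built from $\bar f$.

\subsection{A first heuristic argument: the frozen dynamics}
Equation \eqref{eq:VPL} is the forward equation of the McKean--Vlasov process
\[
\mathrm dx=\eps^{-1}v\dd t,\qquad
\mathrm dv=-\eps^{-1}\nabla U_f\dd t+2b[f]\dd t+\sqrt{2a[f]}\dd W ,
\]
where $f$ is proportional to the law of $(x,v)$. The slow variables are $(E,L)$ and the fast one is the position along the orbit. Freezing the value of $(E,L)$ does not determine the fast motion. One has to freeze the whole distribution $F$, and recover the potential from
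\[
\Delta\phi=\int F\big(|v|^2/2+r^2/2+\phi,L\big)\dd v .
\]
Insert $f^\eps=\bar f+\eps f_1+\dots$ in \eqref{eq:VPL}. The leading order gives $\bar X\bar f=0$, and the next one gives
\[
\partial_t\bar f+\bar X\big(f_1-F_E\,\phi_{f_1}\big)=Q(\bar f,\bar f).
\]
The orbit average removes the second term and leaves \eqref{eq:OA}.

\subsection{A second heuristic argument: stability}
The expansion can only be correct if $w=f^\eps-\bar f$ stays small for $1/\eps$ orbital periods. The linearised fast flow conserves
\[
\frac12\int\frac{w^2}{|F_E|}\dd z-\frac12\int|\nabla\phi_w|^2\dd x ,
\]
which is positive when $\bar\Pi w=0$. It also conserves $\bar\Pi w$. Both quantities are leading terms of exact invariants of the nonlinear fast flow. If we measure $w$ by these invariants, no factor $1/\eps$ appears in the time derivative. What remains is a quadratic term, suitable for Gr\"onwall's inequality, and a linear term which oscillates and so contributes only $O(\eps\|w\|)$.

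\section{Assumptions and main result}\label{s:main}

We set $\mu=e^{-|z|^2/2}$ and $\jb z=(1+|z|^2)^{1/2}$. The space $C_b^\infty$ consists of the smooth functions which are bounded together with all their derivatives, and $\|\cdot\|_{C^\alpha}$ is the usual H\"older norm. Integrals with no indicated measure are over $z\in\R^6$. Positive constants $c,C$ may change from line to line.

\begin{assu}\label{assu}
The function $f_0$ has the following properties.
\begin{enumerate}
\item $f_0/\mu\in C_b^\infty(\R^6)$ and $\inf f_0/\mu>0$.
\item $f_0$ is spherical and $X_{f_0}f_0=0$. Hence $f_0=F_0(H_{f_0},L)$; see Section~\ref{ss:orbits}.
\item $\partial_EF_0\le-cF_0$ for some $c>0$.
\end{enumerate}
\end{assu}

\begin{rem}\label{note:examples}
Let $\Gamma>0$ be any smooth function on $[0,\infty)$ with $\Gamma'<0$, equal to a multiple of $e^{-E}$ for large $E$. Let $V$ be the radial solution of
\[
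\Delta V=3+\int\Gamma(|v|^2/2+V)\dd v,\qquad V(0)=0 .
\]
It is global, since the right-hand side is bounded for $V\ge0$, and $V'\ge r$. Then $f_0=\Gamma(|v|^2/2+V)$ satisfies Assumption~\ref{assu}, because $V-U_{f_0}$ is radial and harmonic, hence constant. Thus the central density and the shape of the profile are arbitrary. The temperature of the tail is only a normalisation, as the scaling $f\mapsto\sigma^3f(\sigma z)$ shows.
\end{rem}

\begin{defn}
A \emph{regular solution} of \eqref{eq:OA} on $[0,T]$ is a function $\bar f$ with $\bar f/\mu\in C_b^\infty([0,T]\times\R^6)$, which satisfies Assumption~\ref{assu} uniformly in $t$, and such that
\[
S:=\partial_t\bar f-Q(\bar f,\bar f)\qquad\text{satisfies}\qquad\Pi_{\bar f}S=0 .
\]
\end{defn}

For \eqref{eq:VPL} we use weak solutions which obey the balance laws for the energy
\[
\cH(f)=\frac12\int|z|^2f-\frac12\|\nabla\phi_f\|_2^2
\]
and for convex Casimirs, as inequalities. We write the latter in a form without derivatives of $f$, as in the kinetic formulation of \cite{LPT}. A \emph{test pair} consists of functions of $s>0$,
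\[
\psi=\log s+\theta(t,\log s,L),\qquad p=s\,q(t,z,\log s)\in\R^3,
\]
with the following properties. The function $\theta(t,y,L)\in C_b^\infty$ is even in $L$ and vanishes for $y+|L|\ge C$, and $\psi_s\ge0$. The function $q$ is smooth, it and its derivatives grow at most polynomially in $z$, and it vanishes unless $|\log(s/\mu)|\le C$. Put $\Psi=\int_0^s\psi$ and, with $\nabla_v$ taken at fixed $s$,
\begin{gather*}
\Gamma_0=\Psi_t+8\pi s(s\psi-\Psi),\qquad
\Gamma_1=\int_0^s\nabla_v(\nabla_v\psi+2\psi_sp)+\psi_s\,p\otimes p,\qquad
\Gamma_2=2\int_0^s(\nabla_v\psi+\psi_sp),\\
\Lambda(t,k)=\int\Gamma_0(k)+a[k]:\Gamma_1(k)+b[k]\cdot\Gamma_2(k).
\end{gather*}
Here $\Gamma_i(k)$ means $\Gamma_i$ evaluated at $s=k(z)$. For a positive Schwartz function $k$,
\begin{equation}\label{eq:identity}
\int\Psi_t(k)+\psi(k)Q(k,k)=\Lambda(t,k)-\int\psi_s(k)\,a[k]\big(\nabla_vk-p(k)\big)\cdot\big(\nabla_vk-p(k)\big).
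\end{equation}
To check this, integrate $\psi(k)\,a:\nabla_v^2k$ by parts and complete the square. Then apply the formula $\int m(k)\cdot\nabla_vk=-\int\int_0^k\nabla_v\cdot m\dd s$ to $m=a(\nabla_v\psi+2\psi_sp)+\psi b$, using $\nabla_v\cdot b=-8\pi k$. We also record that
\begin{equation}\label{eq:Gamma}
|\partial_s\Gamma_i|\le Cr^{3-i}\,\mathbf 1_{s\le Ce^{-L}}+C\jb z^C\,\mathbf 1_{s\le C\mu},\qquad i=1,2 .
\end{equation}

\begin{defn}
A \emph{weak solution} of \eqref{eq:VPL} on $[0,T]$ is a bounded spherical function $f\ge0$, weak-$*$ continuous in time, with $\sup_t\int\jb z^2f<\infty$, such that the following hold. Equation \eqref{eq:VPL} is satisfied in distributions, with $Q(f,f)=\nabla_v^2:(a[f]f)-2\nabla_v\cdot(b[f]f)$. For every $t$ and every test pair,
\begin{equation}\label{eq:weak}
\cH(f(t))\le\cH(f(0)),\qquad
\Big[\int\Psi(f)\Big]_0^t\le\int_0^t\Lambda(t',f(t'))\dd t' .
\end{equation}
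\end{defn}

All terms are finite by Lemma~\ref{lem:velocity} below. Since $X_fL=0$, identity \eqref{eq:identity} shows that positive spherical Schwartz solutions are weak solutions. Our first two results provide solutions of both equations.

\begin{prop}[Weak solutions]\label{prop:weak}
Let $f^{\rm in}\ge0$ be spherical, with $M=\|f^{\rm in}\|_\infty<\infty$ and $\int\jb z^2f^{\rm in}<\infty$. For every $\eps>0$ and $T<1/(8\pi M)$, equation \eqref{eq:VPL} has a weak solution on $[0,T]$ with this datum, and $\|f(t)\|_\infty\le M/(1-8\pi Mt)$.
\end{prop}

\begin{prop}[The averaged equation]\label{prop:regular}
Under Assumption~\ref{assu} there are $T_0>0$ and a regular solution of \eqref{eq:OA} on $[0,T_0]$ with $\bar f(0)=f_0$.
\end{prop}

Let $\Ent(f|\bar f)=\int f\log(f/\bar f)-f+\bar f$.

\begin{thm}[Main result]\label{thm:main}
\begin{enumerate}
\item Let $\bar f$ be a regular solution of \eqref{eq:OA} on $[0,T]$ and let $K>0$. There is a constant $C$ such that, for all $\eps\in(0,1]$, every weak solution $f^\eps\le K$ of \eqref{eq:VPL} on $[0,T]$ with $\Ent(f^\eps(0)|\bar f(0))\le1$ satisfies
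\[
\sup_{t\le T}\Ent\big(f^\eps(t)|\bar f(t)\big)\le C\Big(\Ent\big(f^\eps(0)|\bar f(0)\big)+\eps^2\Big).
\]
\item Let $f_0$ satisfy Assumption~\ref{assu}. There are $T,C>0$ such that \eqref{eq:OA} has a unique regular solution $\bar f$ on $[0,T]$ with datum $f_0$, and the following holds for every $\eps\in(0,1]$. Equation \eqref{eq:VPL} has a weak solution $f^\eps\le2\|f_0\|_\infty$ on $[0,T]$ with datum $f_0$, and every such solution satisfies
\[
\sup_{t\le T}\Big(\int\jb z^2|f^\eps-\bar f|+\|\nabla\phi_{f^\eps}-\nabla\phi_{\bar f}\|_2\Big)\le C\eps .
\]
\end{enumerate}
\end{thm}

The last result shows that the rate is optimal. It also shows that H\'enon's equation in the energy alone is not the limit, even for isotropic data.

\begin{prop}\label{prop:sharp}
Let $f_0$ be as in Note~\ref{note:examples}, with $e^E\Gamma(E)$ monotone and not constant. Then, in Theorem~\ref{thm:main}(2), the function $L\mapsto\partial_tF(0,E,L)$ is not constant for any large $E$, and
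\[
\liminf_{\eps\to0}\ \eps^{-1}\sup_{t\le T}\|f^\eps-\bar f\|_1>0 .
\]
\end{prop}

\section{Proof of Proposition~\ref{prop:weak} and of Proposition~\ref{prop:regular}}\label{s:exist}

We begin with Proposition~\ref{prop:regular}, which needs some preparation.

\subsection{Orbits in a frozen potential}\label{ss:orbits}
Let $k\ge0$ be spherical with $k/\mu\in C_b^\infty$. Write $\phi,U,H,X,\Pi$ for the objects built from $k$, and $\Phi_\tau$ for the flow of $X$. Along an orbit,
\begin{equation}\label{eq:Hill}
\frac{\mathrm d^2}{\mathrm d\tau^2}(x\cdot v)=-\kappa^2\,x\cdot v,\qquad
\kappa^2=U''+\frac{3U'}r=4+\rho_k+\frac{\phi'}r\ \ge\ 4+\rho_k .
\end{equation}
Since $(r^3U')'=r^3\kappa^2>0$, the effective potential $U+L^2/(2r^2)$ has a single critical point for $L>0$. Hence $(H,L)$ determines the orbit up to a rotation, and a spherical function $f$ with $Xf=0$ has the form $F(H,L)$. Spherical functions are periodic along each orbit. By Sturm comparison in \eqref{eq:Hill}, the radial period $\tau_0$ lies in $[2\pi/\sup\kappa,\pi]$. If $f=F(H,L)$ and $u=u(r)$, then
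\begin{equation}\label{eq:FE}
F_E=\frac{x\cdot\nabla_vf}{x\cdot v}=\frac{\partial_{v_r}f}{v_r},\qquad
\nabla u\cdot\nabla_vf=F_E\,Xu ,
\end{equation}
where $v_r=x\cdot v/r$. Such an $f$ is even in $v_r$, so $|F_E|\le\|\nabla_v^2f\|_\infty$.

\begin{lemma}\label{lem:flow}
For $\alpha\ge0$ we have $\|D\Phi_\tau\|_{C^\alpha}\le C\jb\tau^C$, where $C$ depends only on $\alpha$ and on a bound for $\|\nabla^2\phi\|_{C^\alpha}$.
\end{lemma}

\begin{proof}
Let $\alpha=0$. By density we may assume that $L\neq0$ and $x\cdot v\ne0$ at $z$. There is a rotation $O$ with $\Phi_{\tau_0}(z)=Oz$. The matrix $A=O^{-1}D\Phi_{\tau_0}(z)$ is bounded because $\tau_0\le\pi$, and $D\Phi_{n\tau_0}(z)=O^nA^n$ because the flow commutes with rotations.

We have $AX(z)=X(z)$, and $A(\xi z)=(O^{-1}\xi O)z$ for $\xi\in\mathfrak{so}(3)$. These vectors span the four-dimensional space $\ker\mathrm dH\cap\ker\mathrm dL$. Since $H$ and $L$ are conserved, $A$ acts as the identity on the quotient. So all eigenvalues of $A$ have modulus one. In its Schur form, $A$ is the sum of a unitary diagonal matrix and a bounded strictly triangular one. A product with six factors of the second kind vanishes, whence $|A^n|\le Cn^5$. As $\tau_0\ge c$, we get $|D\Phi_\tau|\le C\jb\tau^5$; negative times follow by reversibility.

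Higher derivatives of $\Phi_\tau$, and their differences at two points, solve the linearised equation with sources made of lower order terms. Duhamel's formula and induction give the general case.
\end{proof}

If $\phi$ depends on a parameter $t$, with $\partial_t^j\nabla\phi\in C_b^\infty$, Duhamel's formula gives bounds of the same form for $\partial_t^j\Phi_\tau$, $j\ge1$.

Fix an even Schwartz function $\zeta\ge0$ with $\int\zeta=1$ and $\zeta>0$ on $[-5,5]$, whose Fourier transform is supported in $[-1,1]$. Let $\omega(\tau)=\int_{-\infty}^\tau\zeta-\mathbf 1_{\tau>0}$, which is odd and rapidly decreasing. Write $e^{\tau X}u=u\circ\Phi_\tau$. All radial frequencies $2\pi/\tau_0$ are at least $2$. Therefore, on spherical functions,
\begin{equation}\label{eq:filter}
\Pi=\int\zeta(\tau)e^{\tau X}\dd\tau,\qquad\text{and we set}\qquad
\cJ=\int\omega(\tau)e^{\tau X}\dd\tau .
\end{equation}
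These operators preserve $C_b^\infty$, by Lemma~\ref{lem:flow}, and commute with multiplication by functions of $(H,L)$. The projection $\Pi$ is symmetric in $L^2(\mathrm dz)$, and
\begin{equation}\label{eq:algebra}
X\Pi=\Pi X=0,\qquad X\cJ=\cJ X=1-\Pi,\qquad\Pi\cJ=\cJ\Pi=0 .
\end{equation}

\begin{lemma}[Antonov's bound]\label{lem:Antonov}
Let $f=F(H,L)$ be a positive Schwartz function with $F_E<0$. For every radial $u\in C^1(\R^3\setminus\{0\})$,
\[
\int|F_E|\,(u-\Pi u)^2\le\int\frac{\rho_f}{4+\rho_k}\,|\nabla u|^2\dd x .
\]
\end{lemma}

\begin{proof}
Follow a non-circular orbit with $L>0$ from pericentre to apocentre, and let primes denote $\tau$-derivatives. The function $y=x\cdot v$ is positive, with simple zeros at the two ends. Let $\sigma'=u-\Pi u$, with $\sigma=0$ at the first end. By time symmetry $\sigma=0$ at the second end too. By \eqref{eq:Hill},
\[
\int(\sigma'^2-\kappa^2\sigma^2)\dd\tau=\int y^2\big((\sigma/y)'\big)^2\dd\tau\ge0 .
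\]
Hence $\|\sigma'\|^2=-\int\sigma u'\dd\tau\le\|\kappa\sigma\|\,\|u'/\kappa\|\le\|\sigma'\|\,\|u'/\kappa\|$, with norms in $L^2(\mathrm d\tau)$. In other words $\Pi(u-\Pi u)^2\le\Pi(v_r^2|\nabla u|^2/\kappa^2)$. Multiply by $|F_E|$ and integrate. By \eqref{eq:FE}, $\int|F_E|v_r^2\dd v=-\int v_r\partial_{v_r}f\dd v=\rho_f$, which concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:regular}}
The averaged operator involves third derivatives of the potential, so its coefficients are one derivative rougher than $\bar f$. We recover this derivative by parabolic smoothing. The ellipticity degenerates at infinity, but all the coefficients degenerate at the same rate.

We use two facts about linear equations $\partial_tg=\mathcal Ag$, where $\mathcal A$ is a second order operator with nonnegative principal part and coefficients piecewise continuous in $t\in[0,1]$.
\begin{itemize}
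\item[(O)] (Oleinik; see \cite[Section 3.2]{SV}.) If the coefficients and the datum are in $C_b^\infty(\R^6)$, uniformly in $t$, there is a unique solution in the same class, and it obeys the maximum principle. For integers $m\ge2$, its $C^m$ norm is bounded in terms of the $C^m$ norms of the coefficients and of the datum.
\item[(S)] (Schauder; see \cite{Bra,KP}.) Let $\alpha\in\{\frac52,\frac72,\dots\}$ and let $B$ be a ball with radius in $[1/M,1]$. Suppose that on $B$ the coefficients are bounded by $M$ in $C^{\alpha-1}$, and that the principal part is at least $1/M$. Then, on any time interval $[0,t']$ with $t'\le1$,
\[
\sup_t\|g\|_{C^{\alpha+1}(B/2)}\le C_\alpha M^{C_\alpha}\big(\|g(0)\|_{C^{\alpha+1}(B)}+\sup|g|\big).
\]
\end{itemize}
The polynomial dependence on $M$ in (S) comes from the usual proof. For coefficients depending only on $t$ it follows from the explicit Gaussian kernel. The variation of the coefficients is absorbed on balls of radius $cM^{-C}$, and the cut-offs and interpolations then cost powers of $M$.

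The proof is in four steps. We solve a delayed problem, bound its potential, bound its solution, and remove the delay. Dots denote $t$-derivatives.

\smallskip\noindent\textbf{Step 1: a delayed problem.}
Fix $\delta>0$ and let $f(t)=f_0$ for $t\le0$. Put $k(t)=f(t-\delta)$, and let $\phi,H,X,\Pi,\cJ$ be built from $k(t)$. We look for $f=e^{-H}g$. Define
\[
\cP g=e^HQ(k,e^{-H}g)+\dot\phi g
=a:\nabla_v^2g-2av\cdot\nabla_vg+\big(av\cdot v-\operatorname{tr}a+8\pi k+\dot\phi\big)g,
\]
where $a=a[k]$. Since $\mathsf a(u)u=0$,
\begin{equation}\label{eq:av}
av=\mathsf a*_v(vk),\qquad av\cdot v=\mathsf a*_v(v\otimes v\,k),
\end{equation}
with the obvious contractions. So the coefficients of $\cP$ are in $C_b^\infty$. Set
\[
\bar\cP=\int\zeta(\tau)\,e^{\tau X}\cP e^{-\tau X}\dd\tau,\qquad
\cB=\int\omega(\tau)\,e^{\tau X}(\nabla\dot\phi\cdot\nabla_v)e^{-\tau X}\dd\tau .
\]
These are differential operators on $\R^6$, because $e^{\tau X}\partial_{v_j}e^{-\tau X}$ is the vector field $(D\Phi_\tau)^{-1}\partial_{v_j}$. Their coefficients are in $C_b^\infty$ by Lemma~\ref{lem:flow}. Using (O), we solve
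\begin{equation}\label{eq:delay}
\partial_tg=(\cB+\bar\cP)g,\qquad g(0)=g_0:=e^{H_{f_0}}f_0,
\end{equation}
on the intervals $[n\delta,(n+1)\delta]$, one after the other. The solution is positive and spherical.

We claim that $\Pi g=g$. On spherical functions, \eqref{eq:filter} gives $\Pi\bar\cP=\bar\cP\Pi=\Pi\cP\Pi$. As $\dot X=-\nabla\dot\phi\cdot\nabla_v$ and $\omega$ is odd, it also gives $\cB\Pi=-\cJ\dot X\Pi$ and $\Pi\cB=\Pi\dot X\cJ$. Differentiating $X\Pi=\Pi X=0$ and using \eqref{eq:algebra},
\[
(1-\Pi)\dot\Pi=-\cJ\dot X\Pi,\qquad\dot\Pi(1-\Pi)=-\Pi\dot X\cJ .
\]
Since $\Pi^2=\Pi$, the left-hand sides add up to $\dot\Pi$. Thus $\dot\Pi=\cB\Pi-\Pi\cB$, and $\Pi g$ solves \eqref{eq:delay} too. The claim follows by uniqueness.

Hence $f=F(t,H,L)$, and by \eqref{eq:FE} equation \eqref{eq:delay} becomes
\begin{equation}\label{eq:ft}
\partial_tf=F_E(1-\Pi)\dot\phi+\Pi Q(k,f)=\cJ(\nabla\dot\phi\cdot\nabla_vf)+\Pi Q(k,f).
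\end{equation}
In particular the mass of $f$ is constant.

\smallskip\noindent\textbf{Step 2: bounds on the potential.}
Suppose that, on an interval $[0,t_1]$ with $t_1\le1$,
\begin{equation}\label{eq:boot}
\|g-g_0\|_{C^3}+\|\phi-\phi_{f_0}\|_\infty\le\eta .
\end{equation}
We fix $\eta$, depending only on $f_0$, so small that \eqref{eq:boot} implies $g\ge c$, $|\rho_f-\rho_{f_0}|\le1$ and $-Cf\le F_E\le-cf$. For the last bounds, apply $v_r^{-1}\partial_{v_r}$ to $g-g_0$, which is even in $v_r$. Then $\rho_k\ge\rho_f-2$, so $\rho_f/(4+\rho_k)\le\vartheta$ for a fixed $\vartheta<1$. In Steps 2 and 3, constants do not depend on $\delta$ or $t_1$.

Let $B_z$ be the ball with centre $z$ and radius $1/\jb z$. We write $u=O_\alpha(m)$ if $\|u(t)\|_{C^\alpha(B_z)}\le C\jb z^Cm(t,z)$ for all $z$ and all $t\le t_1$. The weights $m$ will be $1$, $\mu$ and
\[
\mu_x=e^{-r^2/2},\qquad\lambda=e^{-r_-^2/2},
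\]
where $r_-(t,z)=\min_{0\le\tau\le\pi}|x(\tau)|$ is the pericentre distance of the orbit through $z$. Since $r_-$ is Lipschitz in $z$, each weight varies by a bounded factor on $B_z$. Along an orbit $\mu$ and $\jb z$ vary by bounded factors, and $\mu_x\le\lambda$.

Assume that $g=O_\alpha(1)$ for some $\alpha\in\{\frac52,\frac72,\dots\}$. We have $\Delta\phi(t+\delta)=\int e^{-H}g\dd v$, and $\phi$ is bounded. Repeated use of elliptic estimates gives
\begin{equation}\label{eq:phi}
\|\phi\|_{C^{\alpha+2}}\le C,\qquad f,k=O_\alpha(\mu),\qquad\Pi Q(k,f)=O_{\alpha-2}(\mu).
\end{equation}
Next, $\dot\phi=0$ for $t<\delta$, and $\Delta\dot\phi(t+\delta)=\int\partial_tf(t)\dd v$. Multiply this by $\dot\phi(t+\delta)$. By \eqref{eq:ft}, Lemma~\ref{lem:Antonov}, and the Cauchy--Schwarz and Sobolev inequalities,
\[
\|\nabla\dot\phi(t+\delta)\|_2\le\vartheta\,\|\nabla\dot\phi(t)\|_2+C .
\]
So $\nabla\dot\phi$ is bounded in $L^2$ and $\dot\phi$ in $L^6$. As $\Pi$ is a contraction of $L^6(e^{-H}\mathrm dz)$, \eqref{eq:ft} bounds $\Delta\dot\phi$ in $L^1\cap L^6$, hence $\dot\phi$ in $C^{3/2}$.

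Suppose that $\dot\phi$ is bounded in $C^\beta$, for a half-integer $\beta\in[\frac32,\alpha-1]$. The second form of \eqref{eq:ft} and Lemma~\ref{lem:flow} give $\partial_tf=O_{\beta-1}(\mu)$, so $\dot\phi$ is bounded in $C^{\beta+1}$. We thus reach $\partial_tf=O_{\alpha-2}(\mu)$. Finally, $\Delta\dot\phi$ is radial with zero integral, so $\partial_r\dot\phi=-r^{-2}\int_r^\infty\Delta\dot\phi\;r'^2\dd r'$. Therefore
\begin{equation}\label{eq:phidot}
\dot\phi=O_\alpha(\mu_x).
\end{equation}

\smallskip\noindent\textbf{Step 3: bounds on $g$.}
By \eqref{eq:phi} and \eqref{eq:phidot}, the coefficients of $\cP$ and of $\nabla\dot\phi\cdot\nabla_v$ are $O_{\alpha-1}(\mu_x)$. By Lemma~\ref{lem:flow}, those of $\cB+\bar\cP$ are $O_{\alpha-1}(\lambda)$.

The principal symbol of $\bar\cP$ at $(z,\xi)$ is
\[
\int\zeta(\tau)\,a(\Phi_\tau z)\,\xi_v(\tau)\cdot\xi_v(\tau)\dd\tau,
\]
where $(\xi_x,\xi_v)(\tau)=D\Phi_\tau(z)^{-\top}\xi$ solves $\xi_v'=-\xi_x$ and $\xi_x'=\nabla^2U\,\xi_v$. Since $k\ge c\mu$, restricting the convolution to $|v_*|\le1$ gives $a\ge c\mu_x\jb v^{-3}$. Let $I\subset[0,5]$ be an interval of length $\ell=\jb z^{-2}$ which starts at a pericentre. On $I$ we have $a(\Phi_\tau z)\ge c\lambda\jb z^{-3}$. As $|\xi_v''|\le C|\xi_v|$, interpolation gives $\|\xi_v'\|_{L^2(I)}\le C\ell^{-1}\|\xi_v\|_{L^2(I)}$. Also $\int_I|\xi_x|^2+|\xi_v|^2\ge c\ell|\xi|^2$. So $\int_I|\xi_v|^2\ge c\ell^3|\xi|^2$, and the symbol is at least $c\lambda\jb z^{-9}|\xi|^2$.

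For fixed $z$, use the new time $\int_0^t\lambda(t',z)\dd t'\le1$. Then (S) applies on $B_z$ with $M=C\jb z^C$. Covering $B_z$ by such half balls, we obtain $g=O_{\alpha+1}(1)$.

By \eqref{eq:boot} we can start from $\alpha=\frac52$. Hence \eqref{eq:phi} and \eqref{eq:phidot} hold for every $\alpha$. Together with \eqref{eq:av} and Lemma~\ref{lem:flow}, they bound the coefficients of $\cB+\bar\cP$ in $C^m(\R^6)$ for every $m$. By (O),
\begin{equation}\label{eq:uniform}
\|g\|_{C^m}+\|\partial_tg\|_{C^m}+\|\phi\|_{C^m}+\|\dot\phi\|_{C^m}\le C_m .
\end{equation}
The left-hand side of \eqref{eq:boot} is therefore at most $Ct_1$. By continuity, \eqref{eq:boot} and \eqref{eq:uniform} hold on an interval $[0,T_0]$ which does not depend on $\delta$.

\smallskip\noindent\textbf{Step 4: removing the delay.}
Along a sequence $\delta\to0$, the functions $g$ and $\phi$ converge locally uniformly together with all their $z$-derivatives, and their $t$-derivatives converge weak-$*$. The limit $\bar f$ satisfies Assumption~\ref{assu} uniformly in $t$, the limit potential is $\phi_{\bar f}$, and \eqref{eq:delay} and \eqref{eq:ft} hold with $k=f=\bar f$. Applying $\Pi$ to \eqref{eq:ft} gives $\Pi S=0$.

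It remains to prove smoothness in time. The function $u=\dot\phi$ solves
\[
\Delta u-\int\cJ(\nabla u\cdot\nabla_v\bar f)\dd v=\int\Pi Q(\bar f,\bar f)\dd v .
\]
For this linear equation with any radial Schwartz right-hand side, the argument of Step 2 with $\delta=0$ bounds $\|\nabla u\|_2+\|u\|_{C^m}$ by Schwartz seminorms of that side. Suppose that $g$ and $\phi$ have $j\ge1$ time derivatives bounded in every $C^m$. Taking difference quotients in the equation, we see that $\dot\phi$ has the same property. By \eqref{eq:delay}, so does $\partial_tg$. Induction on $j$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:weak}}
We need the following pointwise bounds, which will be used again in Section~\ref{s:proof}.

\begin{lemma}\label{lem:velocity}
Let $0\le k,k'\le K$, and put $e_k=\int|v|^2k\dd v$ and $P_k=r^2\int\min(k,e^{-L})\dd v$. With $C=C(K)$,
\begin{gather*}
\rho_k^{5/3}\le Ce_k,\qquad|v|^{-1}*_vk\le C\rho_k^{2/3},\qquad|v|^{-2}*_vk\le C\rho_k^{1/3},\qquad P_k\le C(r^2e_k)^{1/3},\\
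\int\big(r^2|a[k']|+r|b[k']|\big)\min(k,e^{-L})\dd v\le C\rho_{k'}^{2/3}P_k+\rho_k\le C(r\rho_{k'})^{2/3}e_k^{1/3}+\rho_k .
\end{gather*}
\end{lemma}

\begin{proof}
The first three bounds follow by splitting the integral at a radius and optimising. For the fourth, split at $|v_r|=R$. Since $L=r|v_\perp|$, we get $P_k\le4\pi R+r^2e_k/R^2$, and we optimise in $R$. For the last line use $r|b|\le r^2|b|^2+1$.
\end{proof}

The bound $\|\nabla\phi_k\|_2^2\le C\|\rho_k\|_{6/5}^2\le C(\int k)^{7/6}(\int|v|^2k)^{1/2}$ follows. So the mass, the energy and $K$ control $\int\jb z^2k$. Moreover, $k\mapsto\nabla\phi_k\in L^2$ is weak-$*$ continuous on sets where $K$ and $\int\jb z^2k$ are bounded, by Rellich's theorem.

\smallskip\noindent\textbf{Step 1: regularisation.}
Let $\chi_\delta$ be a radial mollifier in $x$. In \eqref{eq:VPL} replace $\phi_f$ by $\chi_\delta*\chi_\delta*\phi_f$, and $a[f]$ by
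\[
a^\delta=\mathsf a_\delta*_v\chi_\delta*_xf,\qquad
\mathsf a_\delta(u)=\frac{|u|^2I-u\otimes u}{(|u|^2+\delta^2)^{3/2}} ,
\]
with $b^\delta=\nabla_v\cdot a^\delta$. The collision term becomes $a^\delta:\nabla_v^2f+c^\delta f$, where $c^\delta=-\nabla_v\cdot b^\delta$ is the convolution of $\chi_\delta*_xf$ with $6\delta^2(|u|^2+\delta^2)^{-5/2}$. This kernel has integral $8\pi$. Approximate $f^{\rm in}$ in $L^1(\jb z^2\mathrm dz)$ by positive spherical Schwartz functions bounded by $M$.

All kernels are now in $C_b^\infty$, so the nonlinear coefficients and their derivatives are bounded in terms of the mass. As for any McKean--Vlasov equation with such kernels, iteration of the linear problem gives a global positive spherical Schwartz solution $f_\delta$. It conserves the mass and the regularised energy, by the symmetry of the kernels. As in \cite{AP}, the maximum principle gives $\frac{\mathrm d}{\mathrm dt}\|f_\delta\|_\infty\le8\pi\|f_\delta\|_\infty^2$, which is the stated bound. Hence $\int\jb z^2f_\delta\le C$ on $[0,T]$. Multiplying the equation by $f_\delta$,
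\begin{equation}\label{eq:diss}
\int_0^T\!\!\int a^\delta\nabla_vf_\delta\cdot\nabla_vf_\delta\le C .
\end{equation}

\smallskip\noindent\textbf{Step 2: compactness.}
We follow Lions \cite{Lio}. By the equation, a subsequence satisfies $f_\delta(t)\rightharpoonup f(t)$ weak-$*$ for all $t$, with $f$ weak-$*$ continuous. By Lemma~\ref{lem:velocity}, $(\partial_t+\eps^{-1}v\cdot\nabla_x)f_\delta$ is locally bounded in $L^2_{t,x}H^{-2}_v$. The averaging lemma \cite{DLM} states that then $\int f_\delta\xi(v)\dd v$ is compact in $L^2_{\rm loc}$ for each $\xi\in C_c^\infty$. By the moment bound these averages, and $\rho_{f_\delta}$, converge in $L^1_{t,x}$. Along a further subsequence, for almost every $(t,x)$, we get $a^\delta\to a[f]$ and $b^\delta\to b[f]$ locally uniformly in $v$.

Where $\rho_f>0$, the matrix $a[f]$ is positive definite. By Egorov's theorem and \eqref{eq:diss}, $\nabla_vf_\delta$ is locally bounded in $L^2$ on this set, after we remove a set of $(t,x)$ of small measure. There $f_\delta$ is uniformly close to its mollifications in $v$, which converge strongly. Where $\rho_f=0$, the mass of $f_\delta$ tends to zero. Thus $f_\delta\to f$ and $c^\delta\to8\pi f$ in $L^1([0,T]\times\R^6)$.

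\smallskip\noindent\textbf{Step 3: passage to the limit.}
The equation and the energy inequality pass to the limit. By the computation leading to \eqref{eq:identity}, $f_\delta$ satisfies the second inequality of \eqref{eq:weak} with the coefficients $a^\delta,b^\delta$, and with $c^\delta$ in place of the factor $8\pi s$ in $\Gamma_0$. The term $\int\Psi(f_\delta(t))$ is lower semicontinuous, by convexity and the moment bound. The integrand of $\Lambda$ converges in $L^1_{\rm loc}$, since $a^\delta$ and $b^\delta$ are bounded in $L^{5/2}_{\rm loc}$.

We check that its tails are uniformly small. This is clear for the $\Gamma_0$ term, which is at most $Cf_\delta$, and for the Gaussian term in \eqref{eq:Gamma}. It remains to treat $\tilde\rho^{\,2/3}r^2\min(f_\delta,e^{-L})$, where $\tilde\rho=\chi_\delta*\rho_{f_\delta}$. By Lemma~\ref{lem:velocity} and H\"older's inequality, its integral over $\{r>R\}$ is at most $C(\int_{r>R}r\tilde\rho\dd x)^{2/3}\le CR^{-2/3}$. On $\{r\le R\}$, the function $r^2\int_{|v|>R'}\min(f_\delta,e^{-L})\dd v$ is bounded in $L^3$ and is $O(R^2/R'^2)$ in $L^1$. So it tends to zero in $L^{5/3}$ as $R'\to\infty$, uniformly in $\delta$, while $\tilde\rho^{\,2/3}$ is bounded in $L^{5/2}$. This proves \eqref{eq:weak}.\qed

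\section{Proof of the Main Result}\label{s:proof}

Fix a regular solution $\bar f$ on $[0,T]$ and a number $K\ge\sup\bar f$. Constants may depend on both. To build a Casimir adapted to $\bar f$ we have to extend $F$ beyond the energies of actual orbits. The next lemma is proved in Appendix~\ref{app:ext}.

\begin{lemma}\label{lem:ext}
We have $\bar f=F(t,\bar H,L)$ with $F=e^{-E+\gamma(t,E,L)}$, where $\gamma\in C_b^\infty([0,T]\times\R^2)$ is even in $L$, vanishes for $E\le|L|-C$, and satisfies $\partial_E\gamma\le1-c$. Moreover $F_E(t,\bar H,L)/\mu\in C_b^\infty([0,T]\times\R^6)$.
\end{lemma}

Define $\psi$ by $\psi(t,F(t,E,L),L)=-E$. Fix $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$, and let
\begin{equation}\label{eq:p}
p=s\,\chi\big(\log(s/\bar f)\big)\nabla_v\log\bar f .
\end{equation}
By Lemma~\ref{lem:ext}, $(\psi,p)$ is a test pair and $c\le s\psi_s\le C$. We have
\[
\psi(\bar f)=-\bar H,\qquad\psi_s(\bar f)=-1/F_E,\qquad p(\bar f)=\nabla_v\bar f .
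\]
Choose also functions $\psi_j(s,L)\in C_c^\infty((0,\infty)^2)$, $j\ge1$, which are dense in $C_0((0,\infty)^2)$, and put $\Psi_j=\int_0^s\psi_j$.

For a spherical function $0\le f\le K$ we write $w=f-\bar f$ and
\begin{gather*}
N=\Ent(f|\bar f),\qquad
\cN=\int\Psi(f)-\Psi(\bar f)-\psi(\bar f)w,\qquad
D_j=\int\Psi_j(f)-\Psi_j(\bar f),\\
\cR=\cH(f)-\cH(\bar f)+\int\Psi(f)-\Psi(\bar f)=\cN-\tfrac12\|\nabla\phi_w\|_2^2 .
\end{gather*}
Note that $cN\le\cN\le CN$. For $f=f^\eps$ as in Theorem~\ref{thm:main}(1), conservation of mass and the energy inequality bound $\int\jb z^2f^\eps$. Since $f^\eps\le K$, we have the a priori bound $N(t)\le C$. The theorem follows from two estimates.

\begin{lemma}\label{lem:growth}
Let $f=f^\eps$ be as in Theorem~\ref{thm:main}(1), and let $Y(t)=\eps^2+N(0)+\int_0^tN$. Then
\[
\cR(t)\le CY(t)+C\eps\sqrt{N(t)},\qquad D_j(t)^2\le C_j\big(Y(t)+N(t)^2\big).
\]
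\end{lemma}

\begin{lemma}\label{lem:coercive}
There is an integer $J$ such that, for all $t\in[0,T]$ and all spherical $0\le f\le K$ with $N\le1/J$,
\[
\cN\le J\cR+J^2\sum_{j\le J}D_j^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
When $N(t)\le1/J$, the two lemmas give $N\le CY+C\eps\sqrt N+CN^2$ at time $t$. So there are $\delta_1,C_1>0$ such that $N(t)\le\delta_1$ implies $N(t)\le C_1Y(t)$.

The function $Z=Y+\|\nabla\phi_w\|_2^2$ is continuous in time. By Lemma~\ref{lem:growth} and the definition of $\cR$, we have $N\le C_2Z$ at all times. As long as $C_2Z\le\delta_1$, Gr\"onwall's inequality gives $Y\le e^{C_1T}Y(0)$. Since $\|\nabla\phi_w\|_2^2\le CN$ by Lemma~\ref{lem:apriori} below, also $Z\le CY(0)$. If $Y(0)$ is small enough, it follows by continuity that $N\le CY(0)$ on all of $[0,T]$. If it is not, the same inequality follows from $N\le C$. This proves (1).

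For (2), take $T=\min(T_0,1/(16\pi\|f_0\|_\infty))$ and combine (1) with Propositions~\ref{prop:weak} and~\ref{prop:regular} and Lemma~\ref{lem:apriori}. Two regular solutions with the same datum are limits of the same $f^\eps$, so they coincide.
\end{proof}

\subsection{A priori estimates}
Let $\bar f\le C_0\mu$, and split $w=w_1+w_2$ with $w_2=w\mathbf 1_{f>8C_0\sqrt\mu}$. Then $0\le w_2\le K$. Write $I[k]=(|v|^{-1}+|v|^{-2})*_v|k|$, so that $|a[k]|+|b[k]|\le CI[k]$.

\begin{lemma}\label{lem:apriori}
Assume $N\le C$. Then the following hold.
\begin{enumerate}
\item $\int w_1^2\mu^{-1/2}+\int\jb z^2w_2+\int\rho_{w_2}^{5/3}\dd x\le CN$.
\item $\int\jb z^2|w|+\|\rho_{|w|}\|_{3/2}+\|\nabla\phi_w\|_2+\|\nabla\phi_w\|_3\le C\sqrt N$.
\item If $W\ge0$ and $\int W^2\mu^{-1/2}\le CN$, then $\int\jb z^mI[w_i]W\le C_mN$ for $i=1,2$ and every $m$.
\item $\int I[w]\,|w|\le CN$.
\end{enumerate}
\end{lemma}

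\begin{proof}
The integrand of $N$ is at least $w^2/(2\max(f,\bar f))$. Where $f>8C_0\sqrt\mu$, it is also at least $f(1+|z|^2/4)$. With Lemma~\ref{lem:velocity} this gives (1). In particular $\int\rho_{w_2}^m\dd x\le CN$ for $1\le m\le5/3$. Now (2) follows from the Cauchy--Schwarz and Hardy--Littlewood--Sobolev inequalities.

For (3) it suffices to show that $\int I[w_i]^2\mu^{1/4}\le CN$. The part $|v|\le1$ of the kernel is integrable, and contributes at most $C\|w_i\|_2^2\le CN$. The rest of the kernel is at most $2\min(1,|v|^{-1})$. Its convolution with $|w_1|$ is at most $C\rho_{|w_1|}$, and with $w_2$ at most $C\rho_{w_2}^{2/3}$. Both have squared $L^2_x$ norm at most $CN$.

For (4), use (3), the symmetry $\int I[w_1]w_2=\int|w_1|I[w_2]$, and the bound $\int I[w_2]w_2\le C\int(\rho_{w_2}^{4/3}+\rho_{w_2}^{5/3})\dd x$.
\end{proof}

In particular $|\cR|\le CN$ and $|D_j|\le C_j\sqrt N$. The next lemma shows that the collisions cause no loss of moments.

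\begin{lemma}\label{lem:Taylor}
Consider any test pair whose second member is \eqref{eq:p}. There is a bounded function $n(t,z)$ such that, for $0\le f\le K$ with $N\le C$,
\[
\Big|\Lambda(t,f)-\Lambda(t,\bar f)-\int nw\Big|\le CN .
\]
\end{lemma}

\begin{proof}
Let $\bar a=a[\bar f]$, $\bar b=b[\bar f]$ and $G=\Gamma_0+\bar a:\Gamma_1+\bar b\cdot\Gamma_2$. Then $\Lambda(t,f)-\Lambda(t,\bar f)$ is the sum of
\begin{gather*}
A_1=\int G(f)-G(\bar f),\qquad A_2=\int a[w]:\Gamma_1(\bar f)+b[w]\cdot\Gamma_2(\bar f),\\
A_3=\int a[w]:\big(\Gamma_1(f)-\Gamma_1(\bar f)\big)+b[w]\cdot\big(\Gamma_2(f)-\Gamma_2(\bar f)\big).
\end{gather*}

We have $\nabla_v\log\bar f=-v+O(1)$ and $\nabla_v^2\log\bar f=O(1)$, and each $v$-derivative of $\theta$ costs a factor $r$. Hence $\partial_s\Gamma_1$ and $s\partial_s^2\Gamma_1$ are sums of tensors $\xi\otimes\xi'$ with bounded scalar coefficients, where each factor is either $v$ or $O(\jb x)$. Also $\partial_s\Gamma_2$ and $s\partial_s^2\Gamma_2$ are $O(\jb z)$. By \eqref{eq:av},
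\[
|\bar a|+|\bar av|+|\bar av\cdot v|+\jb v|\bar b|\le Ce^{-r^2/2}.
\]
It follows that $|G_s|+s|G_{ss}|\le C$ for $0<s\le K$; the term $\Gamma_0$ is handled by $|s\psi_s|\le C$. By Taylor's formula, $|A_1-\int G_s(\bar f)w|\le C\int\int_{\bar f}^f(f-s)s^{-1}\dd s=CN$.

By \eqref{eq:Gamma}, $|\Gamma_i(\bar f)|\le C\jb z^C\mu$. So $A_2$ is the integral of $w$ against a bounded function, by Fubini's theorem. This function plus $G_s(\bar f)$ is $n$.

Finally, let $W=|w_1|+\min(w_2,\mu)$, which satisfies $\int W^2\mu^{-1/2}\le CN$. By \eqref{eq:Gamma},
\[
|\Gamma_i(f)-\Gamma_i(\bar f)|\le C\jb z^CW+Cr^{3-i}\min(w_2,e^{-L}).
\]
The first term contributes $O(N)$ to $A_3$, by Lemma~\ref{lem:apriori}(3). The second term, paired with $a[w_1]$ and $b[w_1]$, contributes at most $C\int\jb x^2I[w_1]w_2=C\int\jb x^2|w_1|I[w_2]\le CN$. Paired with $a[w_2]$ and $b[w_2]$, it contributes at most
\[
C\int\big(r\rho_{w_2}+e_{w_2}+\rho_{w_2}\big)\dd x\le C\int\jb z^2w_2\le CN,
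\]
by Lemma~\ref{lem:velocity} and Young's inequality.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:growth}}
The proof is in three steps.

\smallskip\noindent\textbf{Step 1: the balance law.}
Take any test pair as in Lemma~\ref{lem:Taylor}. Its value $\psi(\bar f)$ is a function of $(\bar H,L)$, so $\int\psi(\bar f)S=0$. Since $p(\bar f)=\nabla_v\bar f$, identity \eqref{eq:identity} gives $\frac{\mathrm d}{\mathrm dt}\int\Psi(\bar f)=\Lambda(t,\bar f)$. Likewise $\frac{\mathrm d}{\mathrm dt}\cH(\bar f)=\int\bar HQ(\bar f,\bar f)=0$. By \eqref{eq:weak} and Lemma~\ref{lem:Taylor},
\begin{equation}\label{eq:balance}
\Big[\cH(f)-\cH(\bar f)+\int\Psi(f)-\Psi(\bar f)\Big]_0^t\le\int_0^t\Big(\int nw+CN\Big).
\end{equation}
For small $\delta_j>0$, the functions $\psi\pm\delta_j\psi_j$ are increasing in $s$ and form test pairs with $p$. For them the bracket is $\cR\pm\delta_jD_j$, and the right-hand side is at most $C_j\int_0^t\sqrt N$. Since $|\cR|\le CN$,
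\[
|D_j(t)|\le C_j\Big(N(t)+\sqrt{N(0)}+\int_0^t\sqrt N\Big).
\]
This is the second inequality of the lemma.

\smallskip\noindent\textbf{Step 2: the linear term.}
We now use $\psi$ itself, and identify $n$. Differentiate \eqref{eq:identity} along $k=\bar f+\sigma\xi$ at $\sigma=0$, with $\xi\in C_c^\infty$. The last integral in \eqref{eq:identity} is $O(\sigma^2)$. Moreover $\int\psi(\bar f)Q(k,k)=-\int\bar HQ(k,k)=0$ for all $\sigma$, because collisions conserve mass and kinetic energy at each $x$. Hence $n=\psi_t(\bar f)+\psi_s(\bar f)Q(\bar f,\bar f)$. Differentiating $\psi(\bar f)=-\bar H$ in time, we obtain
\[
n=\frac S{F_E}-\partial_t\phi_{\bar f}.
\]
Since $\int Q\dd v=0$, we have $\int w\,\partial_t\phi_{\bar f}=\int\phi_w\,\partial_t\bar f=\int\phi_wS$.

Let $h=\bar\cJ(S/F_E)$. By \eqref{eq:av}, $S/\mu\in C_b^\infty$. By Lemma~\ref{lem:ext} and the bound $|F_E|\ge c\mu$, also $S/F_E\in C_b^\infty$, and so $h\in C_b^\infty([0,T]\times\R^6)$. As $\bar\Pi S=0$, \eqref{eq:algebra} gives $\bar Xh=S/F_E$. Therefore
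\begin{equation}\label{eq:osc}
\int nw=\int(w-F_E\phi_w)\,\bar Xh .
\end{equation}

\smallskip\noindent\textbf{Step 3: averaging.}
We use $h$ as a test function in \eqref{eq:VPL}. This is allowed, after a cut-off, because $(|z|+|\nabla\phi_f|+I[f])f$ is integrable. We have $X_f=\bar X-\nabla\phi_w\cdot\nabla_v$ with $\phi_w$ radial. By \eqref{eq:FE},
\[
-\int\bar f\,\nabla\phi_w\cdot\nabla_vh=\int hF_E\,\bar X\phi_w=-\int F_E\phi_w\,\bar Xh .
\]
Since $\int\bar f\bar Xh=0$, it follows from \eqref{eq:osc} that $\int fX_fh=\int nw-\int w\nabla\phi_w\cdot\nabla_vh$. Note also that $\int hS=\int F_Eh\bar Xh=0$. Subtracting the equation $\partial_t\bar f=Q(\bar f,\bar f)+S$, we find
\[
\int nw=\eps\frac{\mathrm d}{\mathrm dt}\int wh+\int w\,\nabla\phi_w\cdot\nabla_vh-\eps\int w\,\partial_th-\eps\int h\big(Q(f,f)-Q(\bar f,\bar f)\big).
\]
By Lemma~\ref{lem:apriori}, the second term is at most $C\|\rho_{|w|}\|_{3/2}\|\nabla\phi_w\|_3\le CN$, and the third is $O(\eps\sqrt N)$. The last integral equals
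\[
\int(a[f]f-\bar a\bar f):\nabla_v^2h+2(b[f]f-\bar b\bar f)\cdot\nabla_vh ,
\]
which is at most $C\int(I[\bar f]+I[w])|w|\le C\sqrt N$ in absolute value. Integrating in time,
\[
\int_0^t\!\!\int nw\le C\eps\big(\sqrt{N(t)}+\sqrt{N(0)}\big)+C\int_0^t\big(N+\eps\sqrt N\big).
\]
Together with \eqref{eq:balance}, this proves the first inequality of the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:coercive}}
Suppose that the statement fails for every $J=m$, at a time $t_m$ and for a function $f_m$. Put $\sigma_m=\sqrt{\cN_m}$, so that $0<\sigma_m\to0$. Since $|\cR_m|\le C\sigma_m^2$, we get $D_{j,m}/\sigma_m\to0$ for each $j$, and $\limsup\cR_m/\sigma_m^2\le0$.

We use Lemma~\ref{lem:apriori}(1). Along a subsequence, $t_m\to t_*$ and $w_{1,m}/\sigma_m\rightharpoonup w_*$ in $L^2(\mu^{-1/2}\mathrm dz)$. The densities of $w_{1,m}/\sigma_m$ are bounded in a Gaussian-weighted $L^2$ space, which embeds compactly in $\dot H^{-1}$. The densities of $w_{2,m}/\sigma_m$ tend to zero in $L^1\cap L^{6/5}$. Hence $\nabla\phi_{w_m}/\sigma_m\to\nabla\phi_*$ in $L^2$, where $\phi_*=\phi_{w_*}$ is radial, bounded, and $C^1$ away from the origin. From the definition of $\cR$,
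\begin{equation}\label{eq:two}
\|\nabla\phi_*\|_2^2\ge2 .
\end{equation}

From now on $\bar f,F,\bar\Pi$ are taken at time $t_*$. Since $|D_j-\int\psi_j(\bar f,L)w|\le C_j\int w^2\le C_jN$ at every time, we get $\int\psi_j(\bar f,L)w_*=0$ for all $j$. The pair $(\bar f,L)$ determines $(\bar H,L)$. So $w_*$ is orthogonal to every bounded function of $(\bar H,L)$, and in particular to $\bar\Pi\phi_*$.

Consider the integrand of $\cN$ as a convex function of $w$. Its Legendre transform vanishes to first order at the origin and has second derivative $|F_E|$ there. Its third derivative is $O(\mu)$ on bounded sets. Thus, for any bounded $\xi$, Young's inequality at time $t_m$ gives
\[
\sigma_m\int\xi w_m\le\sigma_m^2+\frac{\sigma_m^2}2\int\xi^2|F_E(t_m)|+C\sigma_m^3 .
\]
Take $\xi=\bar\Pi\phi_*-\phi_*$, divide by $\sigma_m^2$, and let $m\to\infty$. By Lemma~\ref{lem:Antonov},
\[
\|\nabla\phi_*\|_2^2=\int\xi w_*\le1+\frac\vartheta2\|\nabla\phi_*\|_2^2,\qquad
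\vartheta=\sup\frac{\rho_{\bar f}}{4+\rho_{\bar f}}<1 .
\]
This contradicts \eqref{eq:two}.\qed

\appendix
\section{Miscellaneous facts}\label{app}

\subsection{Proof of Lemma~\ref{lem:ext}}\label{app:ext}
Write $U=U_{\bar f}$ and $g=e^{\bar H}\bar f=G(t,\bar H,L)$, so that $g\in C_b^\infty$. Restrict $g$ to the points $x=re_1$, $v=ue_2$, with $(r,u)\in\R^2$. There $E=u^2/2+U(r)$, and we take the signed value $L=ru$, with $G$ even in $L$. The map $(r,u)\mapsto(E,L)$ has Jacobian $y^2-u^2$, where $y=r\sqrt{U'/r}$. The function $y-r$ is in $C_b^\infty$, and $|y|\ge|r|$. Off the curves $u=\pm y$, which correspond to circular orbits, the map is a local diffeomorphism onto
\[
\mathcal O=\{E>E_c(t,L)\},\qquad E_c=\inf_r\big(U+L^2/(2r^2)\big).
\]
The function $E_c$ is Lipschitz, and $E_c-|L|$ is bounded.

Let $\mathcal C$ be the class of functions $\beta(t,r,u)\in C_b^\infty$ which, off the curves, depend only on $(t,E,L)$. For these,
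\[
\partial_E\beta=\frac{r\beta_r-u\beta_u}{y^2-u^2},\qquad
\partial_L\beta=\frac{U'\beta_u-u\beta_r}{y^2-u^2}.
\]
On a hyperbola $ru=L\ne0$, the energy has a strict minimum at the circular orbit. So $\beta$ takes equal values at arbitrarily close points on its two sides, and $r\beta_r-u\beta_u=0$ there. The second numerator is $-u/r$ times the first on the curves, so it vanishes too.

Let $\nu$ be either numerator. All its derivatives are $O(1+|r|+|u|)$. The quotient is, up to sign, the second divided difference of $\nu(t,r,\cdot)$ at the points $u,y,-y$, so it is smooth. Where $uy\ge0$ and $|r|+|u|\ge1$, it equals
\[
-\frac1{u+y}\int_0^1\nu_u\big(t,r,y+\sigma(u-y)\big)\dd\sigma,\qquad\text{with }|u+y|\ge|r|+|u| .
\]
All its derivatives are therefore bounded there, and the case $uy\le0$ is symmetric. Thus $\partial_E$ and $\partial_L$ preserve $\mathcal C$. So does the time derivative at fixed $(E,L)$, which is $\partial_t-\dot U\partial_E$. Hence all derivatives of $\log G$ are bounded on the Lipschitz domain $\mathcal O\cap\{0<t<T\}$.

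By Stein's extension theorem \cite[Chapter VI, Theorem 5]{Ste}, $\log G$ extends to a function $\tilde\gamma\in C_b^\infty$, which we make even in $L$. We have $\partial_E\tilde\gamma\le1-c$ on $\mathcal O$, with $c\in(0,1)$. So $\partial_E\tilde\gamma\le1-c/2$ for $E\ge E_c-3d$, with some $d>0$. Let $e(t,L)$ be a mollification of $E_c$, even in $L$, with $|e-E_c|\le d$. Choose a smooth $m\ge-2d$ with $0\le m'\le1$, constant near $-\infty$, and equal to the identity on $[-d,\infty)$. Choose a smooth $0\le\chi\le1$, equal to $1$ on $[-d,\infty)$ and to $0$ near $-\infty$, with $|\chi'|\sup|\tilde\gamma|\le c/4$. Then
\[
\gamma=\chi(E-e)\,\tilde\gamma\big(t,e+m(E-e),L\big)
\]
has the required properties, with $c/4$ in place of $c$.

Finally, $F_E=e^{-\bar H}(G_E-g)$. The function $G_E(t,\bar H,L)$ is smooth on $\R^6$, because $G_E$ is smooth and even in $L$. By \eqref{eq:FE} it equals $x\cdot\nabla_vg/(x\cdot v)$. On the unit ball around a point $z_0$ with $|z_0|\ge2$, divide the numerator and the denominator by $|z_0|$. The numerator is then bounded, all derivatives of both are bounded, and the gradient of the denominator is bounded below. Hadamard's lemma bounds all derivatives of the quotient, uniformly in $z_0$.\qed

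\subsection{Proof of Proposition~\ref{prop:sharp}}
We work at $t=0$ and at large $E$, where $F_E=-F$. Let
\[
\beta=\partial_t\phi_{\bar f}+Q(f_0,f_0)/f_0 .
\]
By \eqref{eq:OA}, $\partial_tF/F=\Pi\beta$ and $S/F_E=(1-\Pi)\beta$. Mass is conserved, so $\partial_t\phi_{\bar f}$ has Gaussian decay, as in \eqref{eq:phidot}. By \eqref{eq:av}, $\beta$ has Gaussian decay in $x$, uniformly in $v$. It is therefore exponentially small in $E$ on circular orbits and at apocentres.

With $a=a[f_0]$, expanding \eqref{eq:av} for large $|v|$ gives
\[
\frac{Q(f_0,f_0)}{f_0}=av\cdot v-\operatorname{tr}a+8\pi f_0=\frac{2\varpi(r)}{|v|}+O\big(e^{-r^2/2}|v|^{-2}\big),
\]
where $\varpi=\int(v_1^2-1)f_0\dd v=\int v_1^2(F+F_E)\dd v$. By the hypothesis on $\Gamma$, the function $\varpi$ has one sign and is not identically zero. On the radial orbit of energy $E$ the time element is $\mathrm dr/\sqrt{2(E-U)}$, so
\[
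\frac{\tau_0}2\,\Pi\beta=\frac1{\sqrt{2E}}\int_0^\infty\partial_t\phi_{\bar f}\dd r+\frac1E\int_0^\infty\varpi\dd r+O(E^{-3/2}).
\]
Whether or not the first integral vanishes, this is at least $c/E$ in absolute value for large $E$. So $\partial_tF$ takes different values on the radial and on the circular orbit of energy $E$. Also $\beta$ is not constant on the radial orbit, so $S(0)\ne0$.

Suppose now that $\sup_t\|w\|_1=o(\eps)$ along a sequence $\eps\to0$. For $\xi\in C_c^\infty(\R^6)$,
\[
\Big[\int\xi w\Big]_0^t=\int_0^t\Big(\frac1\eps\int\big(w\bar X\xi-f^\eps\nabla\phi_w\cdot\nabla_v\xi\big)+\int\xi\big(Q(f^\eps,f^\eps)-Q(\bar f,\bar f)\big)-\int\xi S\Big).
\]
The first inner integral is $O(\|w\|_1)$, because $f^\eps$ is bounded and $\|\nabla\phi_w\|_{L^1_{\rm loc}}\le C\|w\|_1$. The second is $O(\sqrt N)$, as in Step 3 of the proof of Lemma~\ref{lem:growth}. In the limit we get $S=0$ on $[0,T]$, a contradiction.\qed

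\end{document}
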